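\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist{itemsep=2pt,topsep=4pt}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Code}{\mathcal{C}}
\newcommand{\hist}{\mathfrak{h}}
\newcommand{\Dec}{\operatorname{Dec}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\syn}{\mathrm{syn}}
\newcommand{\ket}[1]{\lvert #1\rangle}
\newcommand{\Grade}{\textup{\textsc{Grade}}}
\newcommand{\Agree}{\textup{\textsc{Agree}}}
\newcommand{\Coin}{\textup{\textsc{SyndromeCoin}}}

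\title{Optimal Quantum Byzantine Agreement\\ with Constant Rounds and Linear Quantum Communication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study synchronous binary Byzantine agreement over pairwise classical and quantum channels, against an unbounded, adaptive, full-information adversary that can suppress the messages of a process it has just corrupted. Olkowski (2026) solved this problem for $t\le(1/3-\varepsilon)n$ faults with $O(\log^4n)$ rounds, $O(n\log^8n)$ qubits and $O(n^2\log^8n)$ classical bits in expectation.

We give an error-free algorithm for every $t<n/3$ that uses $O(1)$ rounds, $O(t)$ qubits and $O(nt)$ classical bits in expectation. We also show that $\Omega(nt)$ total communication is necessary, and that an algorithm sending at most $t/8$ qubits in expectation needs $\Omega(t^2/(n\log n))$ rounds. For $t=\Theta(n)$, all three costs are therefore optimal up to constant factors.

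The main ingredient is a classical common coin in which every process sends only $O(1)$ private bits. Committees of constant size commit to a hidden string by announcing its syndrome in a locally testable code. The processes never agree on this syndrome. Local testability lets them translate between their different views of it before the string is opened. The same coin gives information-theoretic agreement over classical private channels with $t<n/3$, $O(1)$ expected rounds and $O(n^2)$ expected bits, improving the bound $O(n^3\log^2n)$ of Asharov and Chandramouli (Eurocrypt 2024).
\end{abstract}

\section{Introduction}\label{sec:intro}

Byzantine agreement asks $n$ processes, up to $t$ of which deviate arbitrarily, to settle on one bit~\cite{PSL80}. Fast randomized solutions rest on a common coin~\cite{BenOr83,Rabin83}, whose cost depends on what can be hidden from the adversary. With private channels, a constant expected number of rounds suffices for all $t<n/3$~\cite{FM97}. If an adaptive adversary sees every state and message, a classical protocol needs $\Omega(t^2/(n\log n))$ rounds~\cite{Efron26}.

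Ben-Or and Hassidim~\cite{BH05} showed that quantum channels restore constant expected time against the second adversary. By the count in~\cite{Olk26}, their coin sends $\Omega(n^4\log n)$ qubits. Olkowski~\cite{Olk26} recently lowered the cost to $O(n\log^8n)$ qubits and $O(n^2\log^8n)$ bits, at the price of $O(\log^4n)$ rounds and resilience $(1/3-\varepsilon)n$. That paper asks whether constant time is compatible with such communication, whether $\Omega(n)$ qubits are necessary, and whether $t<n/3$ can be reached. These questions combine into one:
\begin{quote}
\emph{Can a single algorithm be optimal in resilience, rounds, classical communication and quantum communication?}
\end{quote}
We show that it can, with no logarithmic loss.

\subsection{Model and complexity measures}\label{sec:model}

We use the model of~\cite{Olk26}. The processes $P=[n]$ run in synchronous rounds, and each pair is joined by authenticated classical and quantum channels. There is no setup, prior entanglement or broadcast channel. Local operations are ideal and their cost is not counted.

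The adversary has unbounded power and corrupts up to $t$ processes, permanently and at moments of its choice. It sees all classical data, including measurement outcomes and which channels are used, and it speaks last in every round. It may apply any quantum instrument to the registers it holds, but it cannot touch the registers of uncorrupted processes. When it corrupts a process during a round, it takes over all registers of that process and its undelivered messages.

A process is \emph{honest} until it is corrupted, and \emph{correct} if that never happens. An algorithm \emph{solves agreement} if three conditions hold against every adversary. Correct processes never decide differently. If all correct processes have input $b$, none of them decides $1-b$. With probability $1$, all of them decide and halt.

We write $R$ for the number of rounds until all correct processes have halted, and $Q$ and $C$ for the numbers of qubits and classical bits sent in these rounds. A transmission is charged if its sender is honest at the moment of sending, and every use of a channel costs at least $1$. Bounds on expectations refer to the worst input and adversary.

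\subsection{Main results}\label{sec:results}

\begin{theorem}[Section~\ref{sec:costs}]\label{thm:main}
For all $1\le t<n/3$, there is a quantum algorithm that solves agreement with
\[
\E[R]=O(1),\qquad \E[Q]=O(t),\qquad \E[C]=O(nt).
\]
Each process sends $O(1)$ qubits and $O(n)$ classical bits in expectation.
\end{theorem}

The constants are absolute, but very large. As in~\cite{Olk26}, some local steps use exhaustive search. The algorithm is derived from a classical one, which is of separate interest.

\begin{theorem}[Section~\ref{sec:costs}]\label{thm:classical}
Consider classical processes with private channels and private memory, without erasure or setup, and an unbounded adaptive adversary that can suppress messages as above. For all $1\le t<n/3$, agreement can be solved with $\E[R]=O(1)$ and $\E[C]=O(nt)$. Only $O(t)$ of these bits, in expectation, have to be hidden from the adversary.
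\end{theorem}

\begin{theorem}[Section~\ref{sec:lower}]\label{thm:lower}
There is an absolute constant $c>0$ such that every quantum algorithm solving agreement for $1\le t<n/3$ has the following properties.
\begin{enumerate}[label=(\alph*)]
\item $\sup\E[C+Q]\ge n(t+1)/4$.
\item If $\sup\E[Q]\le t/8$, then $\sup\E[R]\ge c\,t^2/(n\log n)-1$.
\end{enumerate}
\end{theorem}

Thus the total communication in Theorem~\ref{thm:main} is optimal for all $n$ and $t$. Its quantum communication is optimal among constant-round algorithms whenever $t=\omega(\sqrt{n\log n})$. For $t=\Theta(n)$, the trade-off between qubits and rounds is a threshold: $t/8$ qubits leave $\Omega(n/\log n)$ rounds, and $O(t)$ qubits give $O(1)$. The resilience is also optimal, because the impossibility proof for $n\le3t$ in~\cite{FLM86} only wires copies of the processes together and applies equally to quantum channels. Table~\ref{tab:results} compares the upper bounds.

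\begin{table}[t]
\centering\footnotesize
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{@{}llllll@{}}
\toprule
Work & Channels / view & $t$ & Exp.\ rounds & Qubits & Classical bits\\
\midrule
\cite{AC24} & classical, private & $<n/3$ & $O(1)$ & -- & $O(n^3\log^2n)$\\
\cite{MW26} & classical, private & $(\frac14-\varepsilon)n$ & $O(\log n)$ & -- & $\Ot(n^{5/2})$\\
Theorem~\ref{thm:classical} & classical, private & $<n/3$ & $O(1)$ & -- & $O(nt)$\\
\midrule
\cite{BH05} & quantum, full info & $<n/3$ & $O(1)$ & $\Omega(n^4\log n)$ & $\mathrm{poly}(n)$\\
\cite{Olk26} & quantum, full info & $(\frac13-\varepsilon)n$ & $O(\log^4n)$ & $O(n\log^8n)$ & $O(n^2\log^8n)$\\
Theorem~\ref{thm:main} & quantum, full info & $<n/3$ & $O(1)$ & $O(t)$ & $O(nt)$\\
\bottomrule
\end{tabular}
\caption{Byzantine agreement against an unbounded adaptive adversary. The protocol of~\cite{MW26} also works asynchronously.}
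\label{tab:results}
\end{table}

\subsection{Relation to earlier constructions}\label{sec:contrib}

The algorithm of~\cite{Olk26} moves quantum shares up the election tree of King and Saia~\cite{KS11}. We use neither elections nor moving shares. Our main contribution is a way to obtain a coin from a syndrome on which the processes disagree. It relies on the good locally testable codes of Dinur, Evra, Livne, Lubotzky and Mozes~\cite{DELLM22} and of Panteleev and Kalachev~\cite{PK22}.

The other components adapt known ideas. Fixed committees go back to Bracha~\cite{Bracha87}, and Mizrahi and Wattenhofer~\cite{MW26} use them with a majority coin. Our committee broadcast is the phase-king protocol~\cite{BGP89}, with votes counted by a committee. We use replicated secret sharing~\cite{ISN87}, Chaum's pairwise pads~\cite{Chaum88} with dropouts handled as in~\cite{Bonawitz17}, and the information checking of Rabin and Ben-Or~\cite{RB89} in the polynomial form of Patra and Pandu Rangan~\cite{PR10}. Syndromes serve as error-tolerant commitments in~\cite{JW99,DORS08}. Making each process responsible for the consistency of one random value resembles the moderated sharing of Katz and Koo~\cite{KK06}. The passage from private messages to qubits is due to Ben-Or and Hassidim~\cite{BH05} and, in general form, to Li, Sun and Zhu~\cite{LSZ24}. We prove the variant we need, in which public messages stay classical.

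\subsection{Related work}\label{sec:related}

\paragraph{Communication of classical agreement.}
Quadratic lower bounds are due to Dolev and Reischuk~\cite{DR85} for deterministic protocols and to Abraham et al.~\cite{ACD19} for randomized ones. Olkowski~\cite{Olk26} proved $\Omega(t^2)$ for quantum protocols. King and Saia~\cite{KS11} send $\Ot(n^{3/2})$ bits, but they allow error and their adversary cannot suppress messages. Constant expected time with $O(n^2)$ words was known under cryptographic assumptions with setup~\cite{ADDNR19}. To our knowledge, the best previous information-theoretic bound for constant expected time and $t<n/3$ is that of~\cite{AC24}.

\paragraph{Rounds against a full-information adversary.}
Efron's lower bound~\cite{Efron26} strengthens that of Bar-Joseph and Ben-Or~\cite{BB98} for Byzantine faults. Dufoulon and Pandurangan~\cite{DP25} match it up to logarithmic factors without qubits, so Theorem~\ref{thm:lower}(b) is tight up to such factors.

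\paragraph{Organization.}
Section~\ref{sec:overview} describes the ideas. Section~\ref{sec:spec} states what we need from the coin, Section~\ref{sec:agreement} gives the deterministic procedures, and Section~\ref{sec:coin} constructs the coin. Section~\ref{sec:quantum} replaces private messages by qubits, and Section~\ref{sec:costs} counts the costs. Section~\ref{sec:lower} proves the lower bounds.

\section{Overview of the construction}\label{sec:overview}

It suffices to build a constant-round coin in which, for each bit $b$, all honest processes output $b$ with constant probability. We design it classically and keep the number of private bits small, since each of them becomes one qubit.

\subsection{Committing through a syndrome}

We fix $N=\Theta(n)$ committees of constant size, and committee $v$ generates a hidden bit $x_v$. The adversary can capture a small constant fraction of the committees, so it would control the majority of these bits. Instead of opening $x$, the committees first announce its syndrome $Hx$ in a code $\Code$ with sparse parity checks. Each check involves $O(1)$ processes and costs $O(1)$ private bits. The syndrome allows errors made during the later opening to be corrected. It also leaves $x$ uniform in a coset of a large subcode.

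\subsection{Secrets with known differences}

Captured committees can give different processes different syndromes, and agreeing on one of them would be another instance of our problem. So each process $j$ chooses its own vector $z_j$ that nearly explains the syndrome it heard. By local testability, $z_j+x$ is close to a codeword $c_j$. Process $j$ will learn $c_j$ when $x$ is opened, and we call a linear image $\sigma_j$ of $c_j$ its \emph{secret}.

Two processes may have different secrets. However, $z_j+z_{j'}$ is close to $c_j+c_{j'}$, so they can compute $\sigma_j+\sigma_{j'}$ \emph{before} the opening, while each secret is still uniform. This costs $O(n)$ bits per pair, which we can afford along the edges of a constant-degree expander.

\subsection{From differences to a coin}

Suppose that process $i$ is in charge of coordinate $i$ of the secrets. It collects this coordinate of all edge differences and tells each $j$ the bit $\sigma_i[i]+\sigma_j[i]$. After the opening, $j$ can compute $\sigma_i[i]$ for every $i$, and it takes the majority. A faulty $i$ can flip its bit for any recipient, but it must do so without knowing the bit. The faulty processes therefore add fluctuations of order $\sqrt n$, and with constant probability the honest bits outweigh them. In the actual protocol each process is in charge of constantly many coordinates, because false reports can prevent it from placing all honest processes in one consistent set.

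\subsection{Reaching optimal resilience}

When $t$ is close to $n/3$, many committees may have a third of their members corrupted, and those cannot reach agreement by themselves. Almost all committees still have an honest majority, which is enough to count the votes of the whole network. This gives each of them a broadcast channel at a cost of $O(n)$ bits per bit. With broadcast, an honest majority can open a hidden bit reliably, except with a small constant probability.

\section{Protocol specification and randomness requirements}\label{sec:spec}

\subsection{Public and private messages}\label{sec:mixed}

A \emph{mixed protocol} is a classical protocol whose messages are labelled \emph{public} or \emph{private}. At fixed rounds, each process appends a uniform element of a fixed finite set to its \emph{tape}. Its messages are functions of its input, its tape and the messages received in earlier rounds. Its decision and halting time depend only on its input and the public messages it sent and received. Private messages have fixed rounds, endpoints and lengths. A missing or malformed message is read as a fixed default, which is zero for private messages. A process may address a message to itself.

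The adversary sees the inputs, all public messages, and all private messages sent to corrupted processes, as soon as they are sent. On corrupting a process, it learns its tape and every private message sent to it so far. At the end of each round it chooses the messages of all processes corrupted by then. Sections~\ref{sec:agreement} and~\ref{sec:coin} work in this model with $t<n/3$, and messages are public unless we say otherwise.

\subsection{Randomness requirements}

\begin{definition}\label{def:coin}
Consider a procedure with a fixed number of rounds in which each process outputs a bit. The following conditions must hold for every adversary and conditionally on every past, provided that all honest processes run the procedure.
\begin{enumerate}[label=(\alph*)]
\item It is a \emph{$p$-coin} if, for each $b\in\{0,1\}$, with probability at least $p$ all processes honest at its end output $b$.
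\item It is a \emph{$p$-conciliator} if, with probability at least $p$, all processes honest at its end output one bit, and this bit is the input of some process honest at its start.
\end{enumerate}
\end{definition}

The second term is borrowed from Aspnes~\cite{Aspnes12}. A $p$-coin is a $p$-conciliator that ignores its inputs.

\subsection{Code, graph, and committees}\label{sec:objects}

Write $|z|$ for Hamming weight. The following is Theorem~4 of Kalachev and Panteleev~\cite{KP25} at rate $1/2$. It extends the binary codes of~\cite{DELLM22} to every length.

\begin{lemma}[Locally testable codes]\label{lem:ltc}
There are constants $\Delta,\kappa\ge1$ and $\gamma>0$ such that for every $N$ there is a binary matrix $H$ with $N$ columns and the following properties. Each row and column has weight at most $\Delta$. The code $\Code=\ker H$ has dimension at least $N/2$ and distance at least $\gamma N$. For every $z\in\F_2^N$,
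\begin{equation}\label{eq:ltc}
\dist(z,\Code)\le\kappa\,|Hz|.
\end{equation}
\end{lemma}

We use this code with the parameters
\begin{equation}\label{eq:params}
m=144,\qquad N=8mn,\qquad \delta=\min\Big\{\frac1{200\Delta^2},\frac{\gamma}{20\kappa\Delta}\Big\},\qquad p_0=\tfrac14e^{-225m}.
\end{equation}
Columns of $H$ are \emph{variables} and rows are \emph{checks}. We write $v\in\chi$ if variable $v$ occurs in check $\chi$. Let $\Dec(z)$ be a codeword nearest to $z$. All ties in this paper are broken by a fixed rule.

\begin{lemma}[Graph; proof in Appendix~\ref{app:objects}]\label{lem:graph}
There are constants $k$ and $n_0\ge225$ such that for every $n\ge n_0$ some $k$-regular graph $G$ on $P$ has two properties.
\begin{enumerate}[label=(\roman*)]
\item If $|X|>2n/3$, all but at most $\delta n$ vertices have more than $k/2$ neighbors in $X$.
\item Any two disjoint sets of more than $n/m^2$ vertices each are joined by an edge.
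\end{enumerate}
\end{lemma}

Each variable $v$ gets a \emph{committee} $K_v$, which is the neighborhood of a vertex of $G$. Each vertex is used for exactly $8m$ variables. By (i), if $|X|\ge n-t$, then
\begin{equation}\label{eq:committees}
\#\{v:\ |K_v\cap X|\le k/2\}\le\delta N .
\end{equation}

For $Y\subseteq[N]$, let $\Code_Y$ be the space of codewords that vanish on $Y$.

\begin{lemma}[Extraction; proof in Appendix~\ref{app:objects}]\label{lem:extract}
There is a linear map $\Phi:\F_2^N\to\F_2^{[n]\times[m]}$ whose restriction to $\Code_Y$ is surjective whenever $|Y|\le N/100$.
\end{lemma}

The objects $H$, $G$ and $\Phi$ are fixed in advance and known to everyone.

\section{Agreement and broadcast}\label{sec:agreement}

\subsection{Counting votes through a committee}

Let $K\subseteq P$. In a \emph{poll} through $K$, every process sends a value in $\{0,1,\bot\}$ to every member of $K$. For each bit $b$ and each $\theta\in\{t+1,n-t\}$, every member then tells all processes whether it received $b$ at least $\theta$ times. A process \emph{confirms} $(b,\theta)$ if more than half of $K$ say yes.

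In the procedure $\Grade_K$, each process has a bit $e$, its \emph{estimate}, and takes two steps.
\begin{enumerate}
\item Send $e$ in a poll. Set $y=b$ if $(b,n-t)$ is confirmed, and $y=\bot$ if this holds for neither bit.
\item Send $y$ in a second poll. If $(b,t+1)$ is confirmed, set $e=b$. Be \emph{firm} if $(e,n-t)$ is confirmed in this poll.
\end{enumerate}
We say that a set $X$ \emph{supports} $K$ during a procedure if $|X|\ge n-t$, $|K\cap X|>|K|/2$, and all members of $X$ run the procedure and are honest at its end.

\begin{lemma}[Graded agreement]\label{lem:grade}
Let $X$ support $K$ during $\Grade_K$.
\begin{enumerate}[label=(\alph*)]
\item If all of $X$ start with estimate $b$, then all of $X$ end firm with estimate $b$.
\item If a member of $X$ ends firm with estimate $b$, then all of $X$ end with estimate $b$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f=n-|X|\le t$. If $n_b$ members of $X$ send $b$ in a poll, each member of $K\cap X$ receives $b$ between $n_b$ and $n_b+f$ times. Hence a member of $X$ confirms $(b,\theta)$ if $n_b\ge\theta$, and only if $n_b\ge\theta-f$. This gives (a), since both thresholds lie between $f+1$ and $n-f$.

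For (b), suppose that members of $X$ confirm both $(0,n-t)$ and $(1,n-t)$ in the first poll. Then $n-f\ge2(n-t-f)$, so $n\le3t$, a contradiction. Thus at most one of the two bits is sent by members of $X$ in the second poll. If one of them ends firm with $b$, then in that poll $n_b\ge n-t-f\ge t+1$ and $n_{1-b}=0$. All of $X$ confirm $(b,t+1)$, and none confirms $(1-b,t+1)$.
\end{proof}

To \emph{broadcast a bit through $K$}, the sender sends it to all processes, who take it as their estimate. Then one phase is run for each $u\in K$ in turn. In this phase everyone runs $\Grade_K$, process $u$ sends its estimate to everyone, and the processes that are not firm adopt it. The output is the final estimate. Strings are broadcast bit by bit in parallel.

\begin{lemma}[Committee broadcast]\label{lem:broadcast}
If $X$ supports $K$ during a broadcast, then all of $X$ output the same value. If the sender is in $X$, this is the sender's value. For $|K|=O(1)$, broadcasting one bit takes $O(1)$ rounds. The sender and the members of $K$ send $O(n)$ bits each, and the other processes send $O(1)$ bits each.
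\end{lemma}

\begin{proof}
By Lemma~\ref{lem:grade}(a), a common estimate of $X$ is never lost. Consider the phase of some $u\in K\cap X$. By Lemma~\ref{lem:grade}(b), every firm member of $X$ has the same estimate as $u$, and the other members adopt that estimate. The costs can be read off the definition.
\end{proof}

\subsection{Agreement from a conciliator}

Algorithm \Agree{} starts with the inputs as estimates and repeats the following \emph{epoch}.
\begin{enumerate}
\item Run $\Grade_P$.
\item Run a conciliator on the estimates. A process that was not firm in step 1 adopts its output.
\item Run $\Grade_P$. A firm process decides its estimate, unless it has already decided.
\end{enumerate}
A process halts at the end of the epoch following its decision.

\begin{lemma}[From a conciliator to agreement]\label{lem:agree}
With a $p$-conciliator, where $p>0$, \Agree{} solves agreement. The expected number of epochs until all correct processes halt is at most $1/p+2$.
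\end{lemma}

\begin{proof}
Any $n-t$ honest participants support $P$. Let $J$ be the first epoch at whose end some then-honest process has decided, say on $b$. No honest process halts before the end of epoch $J+1$. By Lemma~\ref{lem:grade}(b), all processes honest at the end of epoch $J$ have estimate $b$, and none of them has decided otherwise. By Lemma~\ref{lem:grade}(a), all correct processes keep $b$ and decide it by epoch $J+1$. They halt by epoch $J+2$. If all correct inputs are equal, Lemma~\ref{lem:grade}(a), applied to the set of correct processes, shows that they decide this input in the first epoch.

Now condition on $J\ge i$ and on the execution through step 1 of epoch $i$. With probability at least $p$, the conciliator gives every honest process the same bit $b$, which was the estimate of an honest process after step 1. By Lemma~\ref{lem:grade}(b), every firm honest process already has estimate $b$. So all honest processes enter step 3 with $b$ and decide. Hence $\Pr[J=i\mid J\ge i]\ge p$, and $\E[J]\le1/p$.
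\end{proof}

\section{Implementing the coin with a locally testable code}\label{sec:coin}

Throughout this section $n\ge n_0$. We use a field $\F_q$ of characteristic $2$, whose constant size is fixed in~\eqref{eq:q}.

\subsection{Locked bits}\label{sec:lock}

A \emph{lock} lets a set of processes fix a bit so that one honest member can later convince everybody of its value. Let $K$ be a committee, and let $T\subseteq K$ with $|T|>k/2$. Each $s\in T$ has an input bit $y_s$. All broadcasts go through $K$. The following steps run in parallel, with independent randomness, for every pair $(s,h)\in T\times T$. We call $s$ the \emph{signer} and $h$ the \emph{bearer}.
\begin{enumerate}[label=L\arabic*.]
\item The signer chooses uniform polynomials $F,M$ over $\F_q$ of degree at most $k$, subject to $F(0)=y_s$. For each $u\in K$ it chooses an independent uniform $\alpha_u\in\F_q\setminus\{0\}$. It privately sends $(F,M)$ to $h$ and $(\alpha_u,F(\alpha_u),M(\alpha_u))$ to $u$. Write $(\alpha_u,a_u,a'_u)$ for the triple that $u$ receives.
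\item The bearer chooses a uniform $d\in\F_q$ and broadcasts $d$ and $B=dF+M$.
\item The signer broadcasts a \emph{complaint} if the pair $(d,B)$ that it received violates $B=dF+M$ for its own polynomials. The bearer broadcasts a complaint if its copy of $F$ has $F(0)\ne y_h$.
\end{enumerate}
The lock can be \emph{opened} once, at a scheduled later time. Again all pairs act in parallel.
\begin{enumerate}[label=O\arabic*.]
\item The bearer broadcasts its copy of $F$.
\item Each $u\in K$, having received $F'$ in O1, broadcasts an \emph{approval} if $F'(\alpha_u)=a_u$ or $B(\alpha_u)\ne da_u+a'_u$.
\end{enumerate}
A process \emph{accepts} bearer $h$ with value $y\in\{0,1\}$ if, for every $s\in T$, the polynomial broadcast for $(s,h)$ in O1 has constant term $y$ and more than $k/2$ approvals. It outputs the value of the least accepted bearer, or $0$ if there is none.

A triple $(s,h,u)$ has an \emph{accident} in either of the following cases.
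\begin{enumerate}[label=A\arabic*.]
\item Both $h$ and $u$ are honest at the end of L1, and the polynomials received by $h$ and the element $d$ on its tape satisfy $F(\alpha_u)\ne a_u$ and $dF(\alpha_u)+M(\alpha_u)=da_u+a'_u$.
\item Both $s$ and $u$ are honest at the end of O1, and the polynomial $F'$ received by $u$ differs from the signer's $F$ but agrees with it at $\alpha_u$.
\end{enumerate}

\begin{lemma}[Locks]\label{lem:lock}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item Each triple has an accident with probability at most $(k+1)/(q-1)$.
\item Let $X$ support $K$ during L1--L3. All of $X$ agree on whether there is a complaint. If there is none, the members of the nonempty set $T\cap X$ have a common input $y$. Conversely, if $T\subseteq X$ and all inputs are equal, there is no complaint.
\item If $X$ also supports $K$ during the opening, and there is neither a complaint nor an accident, then all of $X$ output $y$.
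\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fix all randomness except $d$. Until $h$ is corrupted or L2 begins, the execution does not depend on $d$. When $F(\alpha_u)\ne a_u$, only one $d$ solves the equation in A1. So A1 has probability at most $1/q$.

Next fix all randomness except $\alpha_u$. Until $s$ or $u$ is corrupted or O2 begins, $\alpha_u$ affects only the triple sent from $s$ to $u$. Hence all values of $\alpha_u$ for which both are honest at the end of O1 lead to the same $F$ and $F'$. If these differ, they agree at no more than $k$ points. So A2 has probability at most $k/(q-1)$.

(b) The first claim is Lemma~\ref{lem:broadcast}. The sets $T$ and $K\cap X$ are majorities of $K$, so they meet. If $s,h\in T\cap X$ and $y_s\ne y_h$, then $h$ complains. If $T\subseteq X$ and the inputs are equal, both tests in L3 pass, and nobody outside $T$ may complain.

(c) Let $h\in T\cap X$ and $s\in T$. Since $h$ did not complain, its polynomial has $F(0)=y$. Every $u\in K\cap X$ approves it: either $F(\alpha_u)=a_u$, or the absence of A1 gives $B(\alpha_u)\ne da_u+a'_u$. Thus $h$ is accepted.

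Now let any bearer $h'$ be accepted with value $y'$, and take $s\in T\cap X$. Some $u\in K\cap X$ approved the polynomial $F'$ broadcast for $(s,h')$. Since $s$ did not complain, $B(\alpha_u)=da_u+a'_u$. The approval therefore means that $F'(\alpha_u)=a_u=F(\alpha_u)$, where $F$ is the polynomial of $s$. The absence of A2 gives $F'=F$, so $y'=y_s=y$.
\end{proof}

\subsection{The coin protocol}\label{sec:protocol}

A \emph{group} of variable $v$ is a pair $g=(v,T)$ with $T\subseteq K_v$ and $|T|>k/2$. Its members are the elements of $T$, and its broadcasts and locks use the committee $K_v$. Let $\Gamma_v$ be the set of groups of $v$, and let $\Gamma_\chi=\bigcup_{v\in\chi}\Gamma_v$. If $K_v$ has an honest majority, then every group of $v$ has an honest member, and some group of $v$ has only honest members.

The protocol uses two kinds of random bits, which we call \emph{atoms}. Each group $g$ owns a \emph{piece} $r_g$. For each check $\chi$, every two distinct groups $g,g'\in\Gamma_\chi$ jointly own a \emph{pad} $\mu_{\chi,g,g'}=\mu_{\chi,g',g}$. The \emph{holders} of an atom are the members of the groups that own it.

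\Coin{} draws fresh tapes in its first round and has seven stages. The instances within a stage run in parallel.
\begin{enumerate}
\item \textbf{Deal.} The least holder of each atom chooses it uniformly and sends it privately to all holders. Every holder privately forwards its copy to all holders. For each owner $(v,T)$, each member of $T$ broadcasts through $K_v$ whether it saw a copy different from its own. A holder that receives such a report resets its copy to $0$.

\item \textbf{Lock.} Each group $g\in\Gamma_v$ locks every atom it owns. For each $\chi\ni v$, it also locks
\[
y_{\chi,g}=r_g+\sum_{g'\in\Gamma_\chi\setminus\{g\}}\mu_{\chi,g,g'}.
\]
Members compute their inputs from their own copies. A process regards $g$ as \emph{live} if it received no complaint in any lock of $g$, and as \emph{dead} otherwise.

\item \textbf{Announce.} For each $\chi$ and each live $g\in\Gamma_\chi$, the lock of $g$ on $y_{\chi,g}$ is opened. So is its lock on $\mu_{\chi,g,g'}$ for every dead $g'\in\Gamma_\chi$. Process $j$ sets $\syn_j[\chi]$ to the sum of its outputs from these locks. It then chooses $z_j\in\F_2^N$ minimizing $|Hz_j+\syn_j|$.

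\item \textbf{Compare.} Process $j$ sends $z_j$ to its neighbors in $G$. For each neighbor $j'$, it computes $D_{jj'}=\Phi(\Dec(z_j+z_{j'}))$ from the vector it received. It sends the $m$ bits $D_{jj'}[i,1],\dots,D_{jj'}[i,m]$ to each process $i$.

\item \textbf{Align.} Process $i$ chooses sets $U_{i1},\dots,U_{im}\subseteq P$ in turn. The set $U_{i\ell}$ is a largest set that is disjoint from the earlier ones and has a labelling $\lambda_{i\ell}:U_{i\ell}\to\F_2$ with
\begin{equation}\label{eq:label}
\lambda_{i\ell}(j)+\lambda_{i\ell}(j')=D_{jj'}[i,\ell]\qquad\text{for all adjacent }j,j'\in U_{i\ell}.
\end{equation}
The right side is the bit that $i$ received from $j$. Process $i$ sends $(\ell,\lambda_{i\ell}(j))$ to each $j\in U_{i\ell}$, and $(1,0)$ to the processes in none of the sets. Let $(\ell_{ij},\beta_{ij})\in[m]\times\F_2$ be the pair that $j$ receives from $i$.

\item \textbf{Reveal.} The lock on $r_g$ is opened for every live $g$. Process $j$ sets $\tilde x_j[v]$ to the sum of its outputs over the live groups of $v$. It computes $\tilde\sigma_j=\Phi(\Dec(z_j+\tilde x_j))$.

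\item \textbf{Vote.} Process $j$ votes $0$ if $\sum_{i\in P}(-1)^{\tilde\sigma_j[i,\ell_{ij}]+\beta_{ij}}>0$, and $1$ otherwise. It sends its vote to everyone and outputs the majority of the votes it receives.
\end{enumerate}
In stages 3 and 6, each process follows its own opinion of which groups are live. All scheduled broadcasts take place in any case. A process that does not regard a lock as due for opening broadcasts zeros in O1 and O2.

Each variable has at most $2^k$ groups, and each group has at most $1+\Delta+\Delta^22^k$ locks. So the locks of one variable contain at most $\Lambda=k^32^k(1+\Delta+\Delta^22^k)$ triples. We let $q$ be the least power of two with
\begin{equation}\label{eq:q}
\frac{\Lambda(k+1)}{q-1}\le\frac{\delta p_0}{2}.
\end{equation}

\begin{proposition}[Common coin]\label{prop:coin}
\Coin{} is a $(p_0/2)$-coin.
\end{proposition}

The rest of this section proves the proposition. Fix the execution before the coin, the tapes of the processes already corrupted, and the randomness of the adversary. The remaining probability space is the uniform distribution on the fresh tapes.

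\subsection{Binding}\label{sec:binding}

Let $A$ be the set of processes honest at the end of stage 5, and let $A'\subseteq A$ be the set of those honest at the end of stage 7. A variable $v$ is \emph{sound} if $|K_v\cap A|>k/2$. For sound $v$, all of $A$ agree on which groups of $v$ are live.

Consider an atom whose owners belong to sound variables. Its holders in $A$ have equal copies after stage 1. Indeed, they receive the same reports, so either all or none of them reset, and two different copies would have caused a report. We identify the atom with this common copy. Define $x\in\F_2^N$ by
\[
x_v=\sum_{g\in\Gamma_v\text{ live}}r_g\quad\text{for sound }v,\qquad x_v=0\quad\text{otherwise}.
\]
For $j\in A$, define $c_j=\Dec(z_j+x)$ and $\sigma_j=\Phi(c_j)$. These quantities are determined at the end of stage 5.

Let $\mathcal E$ be the event that at most $\delta N$ variables have an accident in one of their locks. By Lemma~\ref{lem:lock}(a), \eqref{eq:q} and Markov's inequality,
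\begin{equation}\label{eq:accidents}
\Pr[\neg\mathcal E]\le p_0/2 .
\end{equation}
The event $\mathcal E$ depends on stage 6 and may be correlated with the secrets, so we will not condition on it. We use instead the event
\[
\mathcal E_0=\big\{\,|\syn_j+Hx|\le2\Delta\delta N\text{ for all }j\in A\,\big\}.
\]

\begin{lemma}[Binding]\label{lem:binding}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item $\mathcal E\subseteq\mathcal E_0$.
\item On $\mathcal E_0$, we have $|z_j+x+c_j|\le\gamma N/5$ for all $j\in A$, and $D_{jj'}=\sigma_j+\sigma_{j'}$ for all adjacent $j,j'\in A$.
\item On $\mathcal E$, we have $\tilde\sigma_j=\sigma_j$ for all $j\in A'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By~\eqref{eq:committees}, on $\mathcal E$ at most $2\delta N$ variables are unsound or have an accident. They occur in at most $2\Delta\delta N$ checks. For any other check $\chi$ and any $j\in A$, Lemma~\ref{lem:lock}(c) gives
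\[
\syn_j[\chi]=\sum_{g\in\Gamma_\chi\text{ live}}\Big(r_g+\sum_{g'\in\Gamma_\chi\setminus\{g\}\text{ live}}\mu_{\chi,g,g'}\Big)=\sum_{v\in\chi}x_v,
\]
because every pad between two live groups appears twice.

(b) The choice of $z_j$ gives $|Hz_j+\syn_j|\le|Hx+\syn_j|$, so $|H(z_j+x)|\le4\Delta\delta N$. By~\eqref{eq:ltc} and~\eqref{eq:params}, $z_j+x$ is within $4\kappa\Delta\delta N\le\gamma N/5$ of $\Code$. It follows that $z_j+z_{j'}$ is within $2\gamma N/5$ of $c_j+c_{j'}$. This is less than half the distance of $\Code$, so $\Dec(z_j+z_{j'})=c_j+c_{j'}$.

(c) Apply~\eqref{eq:committees} and Lemma~\ref{lem:lock}(c) with $X=A'$. They give $|\tilde x_j+x|\le2\delta N\le\gamma N/5$. So $z_j+\tilde x_j$ is within $2\gamma N/5$ of $c_j$ and decodes to it.
\end{proof}

\subsection{Hiding under adaptive corruption}\label{sec:hiding}

The \emph{view} consists of everything that the adversary sees or does through the end of stage 5. It includes all public messages. It therefore determines $A$, and also $\syn_j$, $z_j$, $U_{j\ell}$, $\lambda_{j\ell}$ and $(\ell_{ij},\beta_{ij})$ for all $j\in A$ and $i\in P$.

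A variable is \emph{clean} if it is sound and all variables sharing a check with it are sound. Let $Y$ be the set of variables that are not clean. The view determines $Y$, and $|Y|\le(1+\Delta^2)\delta N\le N/100$.

\begin{lemma}[Hiding]\label{lem:hiding}
The space of tapes can be partitioned into classes such that, on each class, the view is constant and $x$ is uniform on a coset of $\Code_Y$.
\end{lemma}

\begin{proof}
Fix a view. We define an action of $\Code_Y$ on the tapes that produce this view, such that $c\in\Code_Y$ changes $x$ to $x+c$. The orbits are then the required classes.

For clean $v$, let $g_v=(v,K_v\cap A)$. Every atom owned by $g_v$ has only owners that belong to sound variables. So the members of $g_v$ have equal inputs in each of its locks, and $g_v$ is live by Lemma~\ref{lem:lock}(b).

\emph{Changing the atoms.} Let $c\in\Code_Y$. For every clean $v$, add $c_v$ to the piece $r_{g_v}$ on its dealer's tape. For every check $\chi$, let $v_1<\dots<v_a$ be its clean variables, and add $c_{v_i}$ to the pad $\mu_{\chi,g_{v_1},g_{v_i}}$ for $2\le i\le a$. No sum $y_{\chi,g}$ changes. For $g=g_{v_i}$ with $i\ge2$, the change is $c_{v_i}+c_{v_i}=0$. For $g=g_{v_1}$, it is $\sum_ic_{v_i}=(Hc)_\chi=0$, since $c$ vanishes on $Y$. No other group owns a changed atom.

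\emph{Changing the locks.} Consider a lock on a changed atom. It belongs to some $g_v$, so all its signers and bearers lie in $A$. For each pair $(s,h)$, take the points $\alpha_u$ from the tape of $s$ and the element $d$ from the tape of $h$, and put
\[
Z(\zeta)=\prod_{u\in K_v}(1+\zeta/\alpha_u).
\]
This polynomial has degree $k$, satisfies $Z(0)=1$, and vanishes at every $\alpha_u$. Change the signer's tape so that $(F,M)$ becomes $(F+Z,\,M+dZ)$. The new constant term of $F$ is the new value of the atom. All triples sent in L1 stay the same, and so does $B=dF+M$.

\emph{The view is preserved.} We claim that through stage 5 the new execution has the same corruptions and messages as the old one. The only exceptions are private messages between members of $A$ that carry a changed atom or a changed pair $(F,M)$. We argue by induction on time. As long as the claim holds, the adversary has seen the same data, so it makes the same next move. Honest processes outside $A$ have unchanged tapes and unchanged incoming messages.

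It remains to check the messages that members of $A$ compute from changed data. A changed atom is dealt and held within $A$, so it causes no report or reset in either execution. The inputs to the locks on $y_{\chi,g}$ are unchanged. In a changed lock, the triples and $(d,B)$ are unchanged, and neither execution has a complaint. Finally, no member of $A$ opens a changed lock in stage 3, because such a lock holds either a piece or a pad between two live groups. This proves the claim.

The changes are additive in $c$, and they do not affect $A$, the points $\alpha_u$ or the elements $d$. So they define a group action. Since each $g_v$ is live, $x$ becomes $x+c$.
\end{proof}

The view and $Hx$ are constant on each class. Hence $\mathcal E_0$ is a union of classes.

\subsection{Correlating the votes}\label{sec:votes}

Fix a target bit $b$. For $j\in A$, let
\[
S_j=\sum_{i\in P}(-1)^{b+\sigma_j[i,\ell_{ij}]+\beta_{ij}}.
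\]
Let $\mathcal W$ be the event that at most $n/6$ processes $j\in A$ have $S_j\le0$.

\begin{lemma}[Correlated votes]\label{lem:votes}
Conditionally on any class contained in $\mathcal E_0$, the event $\mathcal W$ has probability at least $p_0$.
\end{lemma}

\begin{proof}
Fix one point of the class, with values $x^0$ and $\sigma_j^0$. On the class, $x=x^0+c$ with $c$ uniform in $\Code_Y$. Nearest codewords are unique by Lemma~\ref{lem:binding}(b), so
\[
\sigma_j=\sigma_j^0+\Phi(c)\qquad\text{for all }j\in A.
\]
By Lemma~\ref{lem:extract}, $\Phi(c)$ is uniform. We first show that each honest process gives consistent labels to almost all honest processes. We then find a distribution close to the true one under which almost all $S_j$ are positive.

\emph{Consistent labels.} Fix $i\in A$. By Lemma~\ref{lem:binding}(b), the labelling $j\mapsto\sigma_j^0[i,\ell]$ satisfies~\eqref{eq:label} on every subset of $A$. So the set $A\setminus\bigcup_\ell U_{i\ell}$ was a candidate at each of the $m$ choices. It is no larger than any of the $m$ disjoint sets $U_{i\ell}$, and hence has at most $n/m$ elements.

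On $U_{i\ell}\cap A$, the function $j\mapsto\lambda_{i\ell}(j)+\sigma_j^0[i,\ell]$ takes equal values at adjacent vertices. By Lemma~\ref{lem:graph}(ii), it equals some bit $w_{i\ell}$ at all but at most $n/m^2$ points. Say that $i$ \emph{aligns} $j\in A$ if
\[
\beta_{ij}+\sigma_j^0[i,\ell_{ij}]=w_{i\ell_{ij}}.
\]
Then $i$ aligns all but at most $n/m+m\cdot n/m^2=n/72$ members of $A$. Call $j\in A$ \emph{typical} if at most $n/6$ members of $A$ fail to align it. Counting pairs shows that at most $n/12$ members of $A$ are not typical.

\emph{Independent signs.} Put $w_{i\ell}=0$ for $i\notin A$. The $mn$ signs $\xi_{i\ell}=(-1)^{b+\Phi(c)[i,\ell]+w_{i\ell}}$ are independent and uniform, and
\[
S_j=\sum_{i\in P}\varepsilon_{ij}\,\xi_{i\ell_{ij}},\qquad\text{where }\ \varepsilon_{ij}=(-1)^{\beta_{ij}+\sigma_j^0[i,\ell_{ij}]+w_{i\ell_{ij}}}.
\]
The indices $\ell_{ij}$ and the coefficients $\varepsilon_{ij}$ are constant on the class, also for $i\notin A$. Moreover, $\varepsilon_{ij}=1$ whenever $i\in A$ aligns $j$.

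\emph{Change of measure.} Let $\vartheta=15/\sqrt n\le1$. Let $\nu$ be the distribution under which the signs are independent, with mean $\vartheta$ for $i\in A$ and mean $0$ for $i\notin A$. For typical $j$,
\[
\E_\nu[S_j]\ge\vartheta\,(|A|-n/3)\ge5\sqrt n,\qquad \operatorname{Var}_\nu[S_j]\le n.
\]
Chebyshev's inequality gives $\nu(S_j\le0)\le1/25$. By Markov's inequality, the $\nu$-probability that more than $n/12$ typical $j$ have $S_j\le0$ is at most $12/25$. Hence $\nu(\mathcal W)\ge1/2$.

The density of $\nu$ with respect to the uniform distribution is $\prod_{i\in A,\ell}(1+\vartheta\xi_{i\ell})$. Its second moment is at most $(1+\vartheta^2)^{mn}\le e^{225m}$. By the Cauchy--Schwarz inequality, $1/4\le\nu(\mathcal W)^2\le e^{225m}\,\Pr[\mathcal W]$, where $\Pr$ is conditional on the class.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:coin}]
Lemma~\ref{lem:votes} gives $\Pr[\mathcal W\cap\mathcal E_0]\ge p_0\Pr[\mathcal E_0]\ge p_0-\Pr[\neg\mathcal E_0]$. Using $\mathcal E\subseteq\mathcal E_0$ and~\eqref{eq:accidents},
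\[
\Pr[\mathcal W\cap\mathcal E]\ \ge\ p_0-\Pr[\neg\mathcal E_0]-\Pr[\mathcal E_0\setminus\mathcal E]\ =\ p_0-\Pr[\neg\mathcal E]\ \ge\ p_0/2.
\]
On $\mathcal E$, Lemma~\ref{lem:binding}(c) shows that every $j\in A'$ with $S_j>0$ votes $b$. On $\mathcal W$, there are at least $|A'|-n/6>n/2$ such processes. Their votes reach every member of $A'$, so all of $A'$ output $b$.
\end{proof}

\section{Replacing private messages by qubits}\label{sec:quantum}

The \emph{quantum version} of a mixed protocol is defined as follows. A process prepares each new part of its tape in a uniform superposition. It computes every outgoing message into a fresh register, by the isometry $\ket{a}\mapsto\ket{a}\ket{f(a)}$ on its tape and its received private registers. Here $f$ is the classical message function, with the input and the received public messages substituted. A private message is sent as a quantum register. A public message is measured in the computational basis and sent classically. A missing or malformed private register is replaced by $\ket0$. Tapes and received private registers are kept, so nothing is erased.

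Each private bit thus costs one qubit, and each public bit costs one classical bit. The following lemma is the version of the reduction of~\cite{BH05,LSZ24} that we need.

\begin{lemma}[Simulation]\label{lem:simulation}
Fix a mixed protocol and its inputs. For every adversary of Section~\ref{sec:model} against the quantum version, there is an adversary of Section~\ref{sec:mixed} against the mixed protocol that produces the same joint distribution of public messages, corruptions, decisions and halting times.
\end{lemma}

\begin{proof}
By enlarging the adversary's memory, we may assume that it starts in a pure state and that each outcome of its instruments has one Kraus operator. We let it take every register in transit to or from a process that it corrupts. We treat an omitted private message as a zero register.

Let $\hist$ be the classical history: the public messages sent and delivered, the corruptions, and the adversary's outcomes. The \emph{honest registers} are the tapes and received private registers of the currently honest processes, together with the registers in transit between them. Let $\omega$ range over the values of their tapes. Let $\tau$ range over the values of the private messages that have crossed the current cut. These are the messages sent from now-honest to now-corrupted processes, and those delivered in the other direction.

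Call $(\tau,\omega)$ \emph{consistent} with $\hist$ if the honest processes, run classically on $\omega$ with the incoming messages listed in $\hist$ and $\tau$, send the outgoing messages listed there. A consistent pair determines a basis state $\ket{\tau,\omega}$ of the honest registers. Distinct consistent pairs give orthogonal states, because tapes and incoming messages are stored and determine the outgoing messages.

We construct a classical adversary, the \emph{simulator}, that maintains $\hist$ and knows $\tau$. By induction over the steps of an execution, we find vectors $\psi_{\hist,\tau}$ on the adversary's registers, not depending on $\omega$, with two properties.
\begin{enumerate}[label=(\roman*)]
\item The unnormalized quantum state on the branch $\hist$ is $\sum\psi_{\hist,\tau}\otimes\ket{\tau,\omega}$, summed over the consistent pairs.
\item In the classical execution, $(\hist,\tau,\omega)$ has probability $\|\psi_{\hist,\tau}\|^2$ if the pair is consistent, and $0$ otherwise.
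\end{enumerate}
By orthogonality, these properties give $\hist$ the same probability in both executions, which proves the lemma. They hold initially. There are four kinds of steps.

\emph{Honest steps.} Extending the tapes multiplies every $\psi_{\hist,\tau}$ by the same normalizing factor. When the honest processes send their messages, each consistent triple $(\hist,\tau,\omega)$ has exactly one consistent extension $(\hist',\tau',\omega)$. Both properties hold if $\psi_{\hist',\tau'}$ is $\psi_{\hist,\tau}$ tensored with the basis state of the new entries of $\tau'$.

\emph{Adversarial operations.} For an instrument with Kraus operators $L_o$, put $\psi_{\hist o,\tau}=L_o\psi_{\hist,\tau}$. The simulator samples $o$ with probability $\|\psi_{\hist o,\tau}\|^2/\|\psi_{\hist,\tau}\|^2$. The outcomes determine the adversary's public messages and its choices of whom to corrupt.

\emph{Delivery.} Expand $\psi_{\hist,\tau}=\sum_a\psi_{\hist,\tau a}\otimes\ket a$ in the computational basis of the registers that the adversary delivers to honest processes. This gives (i). The simulator delivers the values $a$ with probability $\|\psi_{\hist,\tau a}\|^2/\|\psi_{\hist,\tau}\|^2$, which gives (ii).

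\emph{Corruption of a process $j$.} Let $\hist'$, $\tau'$ and $\omega'$ refer to the new cut. Let $w$ consist of the tape of $j$ and the entries of $\tau$ that involve $j$. An old consistent pair determines $(w,\tau',\omega')$ and is determined by it, and $\tau=\tau(w,\tau')$ does not depend on $\omega'$.

By induction on rounds, a triple $(w,\tau',\omega')$ arises in this way exactly when two separate conditions hold. First, $(\tau',\omega')$ is consistent with $\hist'$. Second, $j$, run on its tape with the incoming messages listed in $\hist$, $\tau'$ and $w$, sends the outgoing messages listed there. Let $W$ be the set of $w$ satisfying the second condition. It depends only on $\hist$ and $\tau'$.

In the term of (i) indexed by such a triple, the registers handed to the adversary are in a basis state $\ket{w,\tau'}$ that does not depend on $\omega'$. So (i) holds with
\[
\psi_{\hist',\tau'}=\sum_{w\in W}\psi_{\hist,\tau(w,\tau')}\otimes\ket{w,\tau'}.
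\]
The terms of this sum are orthogonal, because the tape and the incoming messages of $j$ determine $w\in W$. Therefore $\|\psi_{\hist',\tau'}\|^2=\sum_{w\in W}\|\psi_{\hist,\tau(w,\tau')}\|^2$. By (ii) for the previous step, this is the classical probability of each consistent $(\hist',\tau',\omega')$. The simulator corrupts $j$, learns $\tau'$, and bases its later choices on $(\hist',\tau')$ alone.
\end{proof}

\section{Parameters and complexity}\label{sec:costs}

\subsection{Cost accounting}

The constants were chosen in the following order: $\Delta,\kappa,\gamma$ in Lemma~\ref{lem:ltc}; then $m,\delta,p_0$ in~\eqref{eq:params}; then $k,n_0$ in Lemma~\ref{lem:graph}; and finally $\Lambda$ and $q$ in~\eqref{eq:q}. None depends on $n$ or $t$. The following bounds for \Coin{} hold on every execution.
\begin{itemize}
\item \emph{Private bits.} A process lies in $8mk$ committees. It therefore holds $O(1)$ atoms and is a signer in $O(1)$ locks. It sends $O(1)$ private bits.
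\item \emph{Broadcasts.} Each committee broadcasts $O(1)$ bits, and the senders are its members. By Lemma~\ref{lem:broadcast}, a process sends $O(n)$ bits for each of its $8mk$ committees and $O(1)$ bits for each of the other $O(n)$ committees.
\item \emph{Other public bits.} In stage 4, a process sends $kN+kmn=O(n)$ bits. In stages 5 and 7, it sends $O(1)$ bits to each process. The schedule is fixed, so messages need no identifiers.
\item \emph{Rounds.} Each stage consists of $O(1)$ successive rounds or batches of broadcasts. So the coin takes $O(1)$ rounds.
\end{itemize}

\subsection{Completion of the upper bound}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:classical}]
The first $3t+1$ processes form the \emph{core} and run \Agree{} among themselves. If $3t+1\ge n_0$, they use \Coin{}. Otherwise each outputs its own public random bit, which is a $2^{-n_0}$-coin. By Proposition~\ref{prop:coin} and Lemma~\ref{lem:agree}, the core solves agreement in $O(1)$ expected epochs. An epoch takes $O(1)$ rounds, in which each core process sends $O(1)$ private bits and $O(t)$ public bits.

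In the round after its decision, a core process sends the decided bit to every process outside the core. Such a process decides $b$ and halts once $t+1$ distinct core processes have sent it $b$. One of these senders is correct, so $b$ is the decision of the core. At least $2t+1$ core processes are correct, so the threshold is reached. This step costs $O(n)$ bits per core process.

We have obtained a mixed protocol with $O(1)$ rounds, $O(t)$ private bits and $O(nt)$ public bits in expectation. Hiding the public messages only weakens the adversary, so Theorem~\ref{thm:classical} follows. By Lemma~\ref{lem:simulation}, the quantum version solves agreement with the same bound on the expected number of epochs. This proves Theorem~\ref{thm:main}.
\end{proof}

\section{Matching lower bounds}\label{sec:lower}

The first bound adapts the two-execution argument of Dolev and Reischuk~\cite{DR85}. It uses the requirement that agreement never fails.

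\begin{proof}[Proof of Theorem~\ref{thm:lower}(a)]
Suppose that $\sup\E[C+Q]<n(t+1)/4$. For $b\in\{0,1\}$, consider the fault-free execution in which all inputs are $b$. There are countably many finite patterns of channel uses and halting times. So some pattern $\pi_b$ with fewer than $n(t+1)/4$ channel uses has positive probability, and on it everyone decides $b$.

Join two processes if they communicate in $\pi_0$ or $\pi_1$. This graph has fewer than $n(t+1)/2$ edges, so some process $j$ has a set $V$ of at most $t$ neighbors. The set $U=P\setminus(V\cup\{j\})$ is nonempty. Give input $0$ to $j$ and input $1$ to $U$, and corrupt $V$.

The adversary runs two worlds. World $0$ consists of the real $j$ and simulated copies of all other processes, with input $0$. World $1$ consists of the real $U$ and simulated copies of $V\cup\{j\}$, with input $1$. The channels between $V$ and $j$ are connected to world $0$, and those between $V$ and $U$ to world $1$. Until a channel between $j$ and $U$ is used in one of the worlds, they evolve as independent fault-free executions. Neither pattern uses such a channel. So with probability $\Pr[\pi_0]\Pr[\pi_1]>0$ both patterns occur. Then $j$ decides $0$ and $U$ decides $1$, although all of them are correct.
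\end{proof}

For the second bound we use Efron's theorem~\cite[Theorem~2.1]{Efron26}. It states that, for $1\le t<n/3$, every classical randomized protocol that solves agreement against a full-information, strongly adaptive, rushing adversary has $\sup\E[R]=\Omega(t^2/(n\log(n+1)))$. This adversary is that of Section~\ref{sec:model}, without quantum operations.

\begin{proof}[Proof of Theorem~\ref{thm:lower}(b)]
Let $\Pi$ be the algorithm. We may assume that $t\ge2$ and that $R^*=\sup\E[R]$ is finite. Put $t'=\lfloor t/2\rfloor$ and $r=\lceil4R^*\rceil$. We build a classical $(1/2)$-conciliator with $r+1$ rounds against $t'$ full-information faults.

Each process runs $\Pi$ for $r$ rounds. It keeps a classical description of its own registers, samples measurement outcomes with the prescribed probabilities, and treats its incoming quantum channels as silent. When $\Pi$ first tells it to send a qubit, it \emph{retires}: it sends nothing from that round through round $r$. In round $r+1$, each process that has decided and not retired sends its decision to everyone. Every process outputs the bit it received most often.

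Given an adversary $\mathcal A_0$ against this procedure, define an adversary $\mathcal A$ against $\Pi$. It follows $\mathcal A_0$ and sends no qubits. In addition, it corrupts each honest process that sends a qubit and suppresses all of that process's messages of the round. It keeps the process silent unless $\mathcal A_0$ corrupts it too. If this would require more than $t-t'$ additional corruptions, $\mathcal A$ \emph{gives up} and corrupts nobody else. It also corrupts nobody after round $r$. Until it gives up, no qubit is delivered. The honest processes then have unentangled states that are determined by their classical records, so the two executions have the same distribution.

If $\mathcal A$ gives up, more than $t-t'\ge t/2$ processes have sent a qubit while honest. One of the last senders is correct, so all these qubits count toward $Q$. By Markov's inequality, this has probability at most $1/4$. Likewise $\Pr[R>r]\le1/4$. So, with probability at least $1/2$, at least $n-t$ processes are neither corrupted nor retired after round $r$, and they have all decided one bit $b$. By validity of $\Pi$, this bit is the input of one of them. At most $t$ processes in total retire or are corrupted by $\mathcal A_0$, so more than $n/2$ deliver $b$ in round $r+1$. All honest processes then output $b$.

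The proof of Lemma~\ref{lem:agree} uses no secrecy. With this conciliator and fault bound $t'$, \Agree{} is therefore a classical full-information protocol with $O(R^*+1)$ expected rounds. Efron's theorem gives $R^*+1=\Omega(t^2/(n\log n))$.
\end{proof}

\section{Conclusions and open problems}\label{sec:conclusions}

For a linear number of faults, a constant number of qubits per process is necessary and sufficient for agreement in constant expected time. This is compatible with optimal resilience and optimal classical communication. Three questions remain.

Our processes use exhaustive search to fit the syndrome, to decode, and to choose the sets $U_{i\ell}$, and the map $\Phi$ is not explicit. Can the same bounds be achieved with polynomial local computation and moderate constants?

The coin needs all alignment messages to arrive before the opening begins. Is there an asynchronous version with $O(n^2)$ bits? This would answer a question of Mizrahi and Wattenhofer~\cite{MW26}.

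Theorem~\ref{thm:lower}(b) does not restrict constant-round algorithms when $t=O(\sqrt{n\log n})$. How many qubits are needed in this range to achieve constant time with $O(nt)$ bits?

\appendix
\section{The graph and the extraction map}\label{app:objects}

\begin{proof}[Proof of Lemma~\ref{lem:graph}]
Let $\eta=\min\{m^{-2},\delta/4\}$, and choose an even $k\ge4$ with $2\sqrt{k-1}+1\le\eta k$. By Friedman's theorem~\cite{Friedman08}, for all large $n$ there is a simple $k$-regular graph on $n$ vertices whose nontrivial eigenvalues have absolute value at most $2\sqrt{k-1}+1$. Let $e(S,S')$ count the ordered adjacent pairs in $S\times S'$. The expander mixing lemma~\cite{AC88} gives
\[
\big|e(S,S')-k|S||S'|/n\big|\le\eta k\sqrt{|S||S'|}.
\]
If $e(S,S')=0$, then $\sqrt{|S||S'|}\le\eta n$, which proves (ii). For (i), let $S'=P\setminus X$, and let $S$ be the set of vertices with at least $k/2$ neighbors in $S'$. Since $|S'|<n/3$, we get $k|S|/6\le\eta k\sqrt{|S|n/3}$. Hence $|S|\le12\eta^2n\le\delta n$.
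\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:extract}]
Choose $\Phi$ uniformly, and fix $Y$ with $|Y|\le N/100$. Then $\dim\Code_Y\ge0.49N$. Surjectivity fails only if some nonzero linear functional on the target vanishes on $\Phi(\Code_Y)$. This has probability at most $2^{mn-0.49N}=2^{-0.365N}$. The binary entropy of $1/100$ is below $0.09$, so there are at most $2^{0.09N}$ sets $Y$. A union bound shows that some $\Phi$ works for all of them.
\end{proof}

\end{document}
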